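\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\wc}{\widetilde{\mathfrak{c}}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hJ}{\widehat{J}}
\newcommand{\hK}{\widehat{\mathcal{K}}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Ab}{\mathbb{A}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
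\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\newtheorem{situation}[definition]{Situation}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\begin{document}
\title{Endoscopy via integration over two-dimensional local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a fundamental lemma over the two-dimensional local ring $R=\Oo[[x]]$, where $\Oo$ is the ring of integers of a local field of any characteristic. It identifies $\kappa$-orbital integrals for an unramified group $G$ over $R$ with counts of orbifold Higgs bundles for the Langlands dual group. The proof combines an integration theory for $R$-points with Poincar\'e duality on the punctured spectrum of $R$. Passing to quotients of $R$, we obtain endoscopic identities over non-maximal orders and finite rings, and we show that non-standard transfer preserves the congruence level. The quotient $\Oo$ gives the Fundamental Lemma for Lie algebras, and nodal orders give transfer to unramified endoscopic groups for all test functions. Both thereby receive purely local proofs.
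\end{abstract}

\tableofcontents

\section{Introduction}

The Fundamental Lemma and the existence of transfer compare orbital integrals on a reductive group $G$ over a local field with those on its endoscopic groups. Both statements are local, but for general $G$ the known proofs are global. Ng\^o \cite{Ngo} deduced the Fundamental Lemma for Lie algebras in equal characteristic from the cohomology of the Hitchin fibration. It passes to $p$-adic fields of large residue characteristic by \cite{Wa06} or \cite{CHL}, and Waldspurger \cite{Wa97} derived transfer from it by means of a trace formula. Local arguments exist in special cases, for instance for unramified elements under a purity hypothesis \cite{GKM} and for unitary groups \cite{BP,Xiao}.

Groechenig, Wyss and Ziegler \cite{GWZ} traced the Fundamental Lemma back to a duality. Generic Hitchin fibres for $G$ and its Langlands dual $\hG$ are dual abelian varieties \cite{DP,CZ}, and $p$-adic integration carries this information to the singular fibres. Their method has been extended to the motivic \cite{FLW} and weighted settings \cite{GP} (for the latter see also \cite{HD}). It requires a projective curve over a finite field, and it treats one test function. This leaves open which \emph{local} duality is responsible for endoscopy.

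In this paper we find such a duality one dimension higher, over the ring $\Oo[[x]]$. For a generic conjugacy class over this ring the Hitchin fibre is replaced by a finite abelian group, a class group of the cameral surface singularity. Ordinary stable orbital integrals are averages of the orders of these groups. We prove an endoscopic identity for the groups themselves, before any average is taken.

\subsubsection*{Statement of the main results}

The following assumptions are in force throughout.

\begin{situation}\label{sit}
\begin{enumerate}[(a)]
\item $F$ is a non-archimedean local field of any characteristic, with ring of integers $\Oo$, uniformiser $\pi$ and residue field $k=\mathbb{F}_q$ of characteristic $p$.
\item $G$ is a reductive group scheme over $\Oo$, given by a based root datum $(X^*,\Phi,X_*,\Phi^\vee)$ with Weyl group $W$ and by a Frobenius automorphism $\theta$. We assume that $p$ does not divide $|W\rtimes\langle\theta\rangle|$. The group scheme over $\Oo$ with the dual root datum is denoted by $\hG$.
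\item $R=\Oo[[x]]$, with maximal ideal $\m$ and punctured spectrum $U=\Spec R\setminus\{\m\}$. The residue field $F_v$ of a closed point $v\in U$ is a local field.
\item $\Sigma$ is a finite set of closed points of $U$, and $m$ is a positive integer prime to $p$. We denote by $\Uc\to U$ the $m$-th root stack along $\Sigma$.
\end{enumerate}
\end{situation}

The Lie algebras $\g$ and $\hg$ have the same Chevalley base $\cc$ (Subsection \ref{sub:reg}). We write $\chi$ for both maps to $\cc$, and $\Delta$ for the discriminant. A regular semisimple point $a$ of $\cc$ determines dual tori $T_a$ and $\hT_a$. We call $b\in\cc(R)$ \emph{generic} if $\Delta(b)$ is square-free and does not vanish at any point of $\Sigma$. A \emph{type} for $b$ is a family
\[\kappa=(\kappa_v)_{v\in\Sigma},\qquad \kappa_v\in\Hom_{F_v}(\mu_m,\hT_{b(v)})=H^0(F_v,X^*(T_{b(v)})/m).\]

A type has two meanings. For $G$ it is a transfer factor. If $\gamma\in\g(R)$ lies over $b$, the position of $\gamma(v)$ relative to the Kostant section is a class $\inv\gamma(v)\in H^1(F_v,T_{b(v)})$. Tate--Nakayama duality then defines
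\[\langle\gamma,\kappa\rangle=\prod_{v\in\Sigma}\langle\inv\gamma(v),\kappa_v\rangle\in\Cb^\times.\]
For $\hG$ it is an orbifold structure. A \emph{Higgs bundle} is a pair $(E,\delta)$, where $E$ is a $\hG$-torsor on $\Uc$ and $\delta\in V_E=\Gamma(\Uc,\ad E)$. The group $\mu_m$ acts on the fibre $E_v$ and fixes $\delta(v)$. If $\chi(\delta)$ is generic, this action is a type $\kappa(\delta)$. Let $\lf_v\subset\ad E_v$ be the fixed subalgebra and put
\[D(\delta)=\prod_{v\in\Sigma}\bigl|\det(\ad\delta(v)\mid \ad E_v/\lf_v)\bigr|_v^{1/2}.\]
This number depends only on the pairs $(\chi(\delta)(v),\kappa_v(\delta))$. All volumes below refer to the canonical measures of Section \ref{sec:int}. On $\g(R)$ and $V_E$ these are the Haar probability measures. Our main result is the following.

\begin{theorem}\label{main}
\begin{enumerate}[(a)]
\item For every generic $b\in\cc(R)$ and every type $\kappa$ for $b$ we have
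\[\sum_{\gamma}\frac{\langle\gamma,\kappa\rangle}{\vol G_\gamma(R)}=\sum_{(E,\delta)}\frac{1}{\vol\Aut(E,\delta)}.\]
Here $\gamma$ runs over the $G(R)$-orbits in $\g(R)$ above $b$, and $(E,\delta)$ runs over the isomorphism classes of Higgs bundles above $b$ of type $\kappa$. Both sums are finite.
\item There are finitely many isomorphism classes of $\hG$-torsors $E$ on $\Uc$. For every bounded Borel function $\psi$ on the space of pairs $(b,\kappa)$ we have
\begin{equation}\label{mainid}
\frac{1}{\vol G(R)}\int_{\g(R)}\sum_\kappa\langle\gamma,\kappa\rangle\,\psi(\chi(\gamma),\kappa)\,d\gamma
=\sum_E\frac{1}{\vol\Aut(E)}\int_{V_E}D(\delta)\,\psi(\chi(\delta),\kappa(\delta))\,d\delta.
\end{equation}
\end{enumerate}
\end{theorem}

If $\psi$ depends only on $\kappa$ and on $b$ modulo an ideal $I$, then \eqref{mainid} becomes an identity over $R/I$. In particular it expresses the $\kappa$-orbital integrals of the lattice $\g(A)$, for any monogenic local $\Oo$-order $A$ in an \'etale $F$-algebra, through stable orbital integrals on the dual side. The case $\Sigma=\emptyset$ already has the following consequences.

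\begin{theorem}\label{nonstd}
\begin{enumerate}[(a)]
\item For every finite quotient ring $A$ of $\Oo[[x]]$ and every $a\in\cc(A)$,
\[\#\{\gamma\in\g(A)\mid\chi(\gamma)=a\}=\#\{\delta\in\hg(A)\mid\chi(\delta)=a\}.\]
\item For every $n\geq1$ and every function $f$ on $\g(\Oo/\pi^n)$ there is a function $\widehat f$ on $\hg(\Oo/\pi^n)$ with the same stable orbital integrals and with $\|\widehat f\|_2\leq\|f\|_2$.
\end{enumerate}
\end{theorem}

For $A=\Oo/\pi^n$, part (a) is the non-standard Fundamental Lemma of \cite{Wa08,Ngo,GWZ} for dual groups. The general case includes $\Zb_p[x]/(p,x)^n$ and every finite quotient of $k[[\pi,x]]$. Next we turn to the classical statements.

\begin{theorem}\label{classical}
Let $H$ be an unramified endoscopic group of $G$, attached to $\kappa$. For every $f\in C_c^\infty(\g(F))$ there is an $f^H\in C_c^\infty(\h(F))$ such that
\[|\Delta_G(a)|^{1/2}\,\mathbf{O}^\kappa_a(f)=|\Delta_H(a_H)|^{1/2}\,\mathbf{SO}_{a_H}(f^H)\]
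for all $a_H\in\cc_H(F)$ whose image $a\in\cc(F)$ is regular semisimple. For $f=1_{\g(\Oo)}$ one can take $f^H=1_{\h(\Oo)}$.
\end{theorem}

The orbital integrals are those of \cite[Section 1]{Ngo}; see \cite{Ko} for the comparison with Langlands--Shelstad transfer factors. To our knowledge Theorems \ref{main} and \ref{nonstd} are new, apart from the case just mentioned. The two assertions of Theorem \ref{classical} are due to Waldspurger and Ng\^o in the settings recalled above (see also \cite{BI} for groups in positive characteristic). Here both follow from the single identity \eqref{mainid}, in all characteristics at once and under the explicit hypothesis of Situation \ref{sit}. We do not treat ramified groups or primes dividing $|W\rtimes\langle\theta\rangle|$.

\subsubsection*{Structure of the proof}

In Section \ref{sec:int} we construct a canonical measure on the $R$-points of a scheme which is smooth over $U$, and we prove a Fubini theorem for it. Smoothness at the closed point is not required, and this is where the second dimension helps. An element of $\g(\Oo)$ has non-regular reduction with positive probability, whereas almost every element of $\g(R)$ is regular on all of $U$.

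Section \ref{sec:higgs} uses this to prove a Weyl integration formula. Since $G$-torsors on $U$ are trivial, the orbits above a generic $b$ form the finite group $H^1(U,J_b)$, where $J$ is the regular centraliser. So the left side of Theorem \ref{main}(a) is either zero or a class number divided by a volume.

Section \ref{sec:dual} shows that the torsion complexes of $J_b$ and $\hJ_b$ are dual. Poincar\'e duality on $U$ then has two consequences. The normalised class numbers for $G$ and $\hG$ agree, and a Higgs bundle of type $\kappa$ exists exactly when the character $\langle-,\kappa\rangle$ is trivial.

The three theorems are proved in Section \ref{sec:proof}. The Fundamental Lemma comes from the quotient $R/(x)$. Transfer comes from the nodal order $R/(x(x-\pi^n))$, whose unit function is the reproducing kernel of the space of functions on $\g(\Oo/\pi^n)$.

The overall plan is modelled on \cite{GWZ}. From there we take the ideas of integrating over generic fibres, of exchanging a character for an orbifold structure, and of passing through $\hH$ to reach $H$. We do not use the results of that paper.

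\section{Integration over two-dimensional local rings}\label{sec:int}

We often use that $\Gamma(U,\Oo_U)=R$ and that vector bundles on $U$ are free. For vectors we abbreviate $\m^nR^N$ to $\m^n$.

\subsection{The canonical measure}

Let $X\subset\Ab^N_R$ be defined by equations $P=(P_1,\dots,P_s)$. We denote by $X(R)^\natural$ the set of $z\in X(R)$ which send $U$ into the smooth locus of $X/R$. It is open, since the condition says that the ideal of the non-smooth locus pulls back to an open ideal of $R$. For such a point put
\[T_z=\ker(dP_z\colon R^N\to R^s)=\Gamma(U,z^*T_{X/R}),\qquad B_n(z)=\{y\in X(R)\mid y\equiv z\bmod\m^n\}.\]
The next lemma is a form of Newton's method in the manner of Tougeron and Elkik \cite{El}.

\begin{lemma}\label{newton}
For $z\in X(R)^\natural$ there is an integer $c\geq0$ with the following properties.
\begin{enumerate}[(a)]
\item Let $y\in R^N$ with $y\equiv z\bmod\m^{c+1}$, and let $n>2c$. If $P(y)\in\m^n$, then $y$ is congruent modulo $\m^{n-c}$ to a point of $X(R)$.
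\item Let $y\in B_{c+1}(z)$ and $n>c$. If $dP_y(t)\in\m^n$, then $t\in T_y+\m^{n-c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a matrix of polynomials whose rows generate the relations among the $P_i$. Then $SP=0$, and $S\,dP=0$ on $X$. By smoothness, $\ker S(z)/\operatorname{im}dP_z$ vanishes on $U$, so it has finite length. The Artin--Rees lemma therefore gives a $c$ such that for $n>c$
\begin{equation}\label{AR}
e\in\m^n,\quad S(z)e\in\m^{n+c+1}\quad\Longrightarrow\quad e\equiv dP_z(w)\bmod\m^{n+1}\ \text{ for some }w\in\m^{n-c}.
\end{equation}
In case (a) take $e=P(y)$, and in case (b) take $e=dP_y(t)$. In both cases $S(y)e=0$, so \eqref{AR} applies. By Taylor's formula $P(y-w)\in\m^{n+1}$, respectively $dP_y(t-w)\in\m^{n+1}$. Iterate and pass to the limit.
\end{proof}

We enlarge $c$ so that $B_{c+1}(z)\subset X(R)^\natural$. Let $y\in B_{c+1}(z)$. By (b), applied to $y$ and to $z$, the groups $T_y\cap\m^n$ and $T_z\cap\m^n$ agree modulo $\m^{n+1}$ for every $n\geq0$. By (a), (b) and Taylor's formula we have, for $n>c$, an equality of sets of residue classes
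\begin{equation}\label{linear}
B_n(y)\equiv y+(T_y\cap\m^n)\pmod{\m^{2n-c}}.
\end{equation}
Thus $B_n(y)$ is a union of exactly $[T_z\cap\m^n:T_z\cap\m^{n+1}]$ balls $B_{n+1}(y')$. This justifies the following definition.

\begin{definition}
The \emph{canonical measure} $\mu_X$ is the Borel measure on $X(R)^\natural$ with $\mu_X(B_n(z))=[T_z:T_z\cap\m^n]^{-1}$ for every $z$ and all large $n$.
\end{definition}

If $X/R$ is smooth of relative dimension $d$, the total volume is $|X(k)|q^{-d}$, as in Weil's formula.

\subsection{Fubini's theorem and volumes of orbits}

Let $\varphi\colon X\to Y$ be a morphism of affine $R$-schemes of finite type. Let $\Omega\subset X(R)^\natural$ be the open set of points $z$ such that $\varphi(z)\in Y(R)^\natural$ and $\varphi$ is smooth along $z(U)$. For $z\in\Omega$ with image $b$, the map $d\varphi_z\colon T_zX\to T_bY$ has finite cokernel, and its kernel is the tangent module $T_zX_b$ of the fibre.

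\begin{proposition}\label{fubini}
For every non-negative Borel function $f$ on $\Omega$,
\[\int_\Omega f\,d\mu_X=\int_{Y(R)^\natural}\Bigl(\int_{\Omega\cap X_b(R)}f(z)\,|\coker d\varphi_z|\,d\mu_{X_b}(z)\Bigr)d\mu_Y(b).\]
\end{proposition}

\begin{proof}
We may assume that $f$ is the characteristic function of a ball $B$. By Lebesgue's differentiation theorem for nested partitions, it suffices to show for every $b$ and all large $n$ that
\begin{equation}\label{ratio}
\mu_X\bigl(B\cap\varphi^{-1}B_n(b)\bigr)=\mu_Y(B_n(b))\int_{B\cap X_b(R)}|\coker d\varphi_z|\,d\mu_{X_b}.
\end{equation}
By Lemma \ref{newton}(b) and Nakayama's lemma, the image of $d\varphi_z$ is locally constant on the compact set $B\cap X_b(R)$. So by Artin--Rees there is a $c$ such that $T_bY\cap\m^n\subset d\varphi_z(T_zX\cap\m^{n-c})$ for all $z$ in this set and all large $n$. By compactness and Lemma \ref{newton}(a) for $X_b$, we may also assume that for large $n$ the balls $B_{n-c}(z)\subset X(R)$ centred at these points cover $B\cap\varphi^{-1}B_n(b)$.

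On such a ball $\varphi$ is affine linear modulo $\m^n$. By \eqref{linear}, the part of the ball which maps to $B_n(b)$ has measure $[T_zX:\Lambda]^{-1}$, where
\[\Lambda=\{t\in T_zX\cap\m^{n-c}\mid d\varphi_z(t)\in\m^n\}.\]
The restriction of $d\varphi_z$ to $\Lambda$ has kernel $T_zX_b\cap\m^{n-c}$ and image $T_bY\cap\m^n$. Hence
\[[T_zX:\Lambda]^{-1}=\mu_{X_b}(B_{n-c}(z)\cap X_b(R))\cdot|\coker d\varphi_z|\cdot\mu_Y(B_n(b)).\]
Summing over the balls gives \eqref{ratio}.
\end{proof}

Now let $X\to U$ be affine and of finite type. It embeds as a closed subscheme of some $\Ab^N_U$, and $X(U)$ is the set of $R$-points of the closure in $\Ab^N_R$. In particular $X(U)$ is compact. Any two such models are dominated by a third, so Proposition \ref{fubini} shows that the canonical measure depends only on $X/U$. For a smooth affine group scheme over $U$ it is therefore a Haar measure.

\begin{corollary}\label{orbits}
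Let a smooth affine group scheme $\Gc/U$ act on an affine $U$-scheme $X$ of finite type. Assume that $X(U)=X(U)^\natural$, and that the orbit map $\Gc\to X$ of every $z\in X(U)$ is smooth. Then $\Gc(U)$ has finitely many orbits on $X(U)$, and
\[\mu_X(\Gc(U)z)=\frac{\vol\Gc(U)}{\vol\Gc_z(U)\cdot|\coker(\Gamma(U,\Lie\Gc)\to T_z)|}.\]
\end{corollary}

\begin{proof}
By Proposition \ref{fubini}, the orbit map pushes $\mu_\Gc$ forward to the restriction of $\mu_X$ to the orbit, multiplied by the denominator above. This proves the formula. By \eqref{ratio} the orbit has full measure in a small ball around $z$. Being closed, it contains that ball. So all orbits are open, and we conclude by compactness.
\end{proof}

\subsection{Square-free values}

The following is a local variant of Ekedahl's sieve \cite{Ek}.

\begin{lemma}\label{sieve}
Let $Q\in R[T_1,\dots,T_N]$ be non-zero modulo every $v\in U$, and geometrically reduced over the fraction field of $R$. Then for almost all $z\in R^N$ the value $Q(z)$ is square-free and does not vanish at any point of $\Sigma$.
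\end{lemma}

\begin{proof}
For a single closed point $v$, the condition $Q(z)\in v$ defines a null set. This deals with $\Sigma$ and with $(\pi)$. Put $C=\Spec R[1/\pi]$.

We claim that if $Z\subset\Ab^M_C$ is closed of codimension at least $2$, then almost all constant sections $\xi\in\Oo^M$ avoid $Z$. For $M=0$ the set $Z$ is empty. In general project to $\Ab^{M-1}_C$. The image of $Z$ lies in a hypersurface $\{Q'=0\}$, and the locus $Z'$ over which $Z$ contains the whole fibre has codimension at least $2$. By induction almost all $\xi'\in\Oo^{M-1}$ avoid $Z'$, and almost all satisfy $Q'(\xi')\neq0$ in $R[1/\pi]$. For such $\xi'$ the set $Z\cap(\xi'\times\Ab^1)$ is finite. As $\Oo$ injects into every residue field of $C$, only finitely many values of the last coordinate are excluded. This proves the claim.

Fix $z\in R^N$, and let $Z\subset\Ab^{2N}_C$ be the common zero locus of $Q(z+\xi+x\eta)$ and its derivative with respect to $x$. It contains no fibre over $C$. It has codimension at least $2$ in the generic fibre, because $Q$ is geometrically reduced, and the value and derivative of $z+\xi+x\eta$ are independent coordinates. By the claim, for almost all $(\xi,\eta)\in\Oo^{2N}$ the element $Q(z+\xi+x\eta)$ has no multiple zero on $C$. Now integrate over $z$ and use translation invariance.
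\end{proof}

\section{Higgs bundles on the punctured spectrum}\label{sec:higgs}

\subsection{Recollection on regular centralisers}\label{sub:reg}

The module $X_*\otimes\Zb_{(p)}$ carries a perfect symmetric form invariant under $W\rtimes\langle\theta\rangle$. Indeed, it is the direct sum of the span of the coroots and of the $W$-invariants. On the first summand we normalise the short coroots of each simple factor to have square $2$. The second is a sum of $\theta$-modules $\Zb_{(p)}[\zeta]$, with $\zeta$ a root of unity of order prime to $p$, and there we use the Hermitian trace form.

We fix such a form. It identifies the Cartan subalgebras of $\g$ and $\hg$ with one space $\tf$, and hence their Chevalley bases with $\cc=\tf/W$. The discriminants agree up to a unit. The form extends to perfect invariant forms on $\g$ and $\hg$.

We use the following facts, for $G$ and for $\hG$. They can be found in \cite[Sections 1 and 2]{Ngo}, and over general base schemes in \cite[Section 4]{BC}. The third goes back to Donagi--Gaitsgory \cite{DG}.

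\begin{enumerate}[(R1)]
\item The map $\chi$ is smooth on the regular locus $\g^{\rm reg}$ and has a Kostant section $\epsilon\colon\cc\to\g^{\rm reg}$. The function $\Delta\circ\chi$ is reduced on geometric fibres. Up to sign, its value at $\gamma$ is the sum of the principal minors of $\ad\gamma$ of size $|\Phi|$.
\item The centraliser over $\g^{\rm reg}$ descends to a smooth commutative affine group scheme $J$ on $\cc$, and $\epsilon$ identifies $[\g^{\rm reg}/G]$ with the classifying stack $BJ$. For a regular section $\gamma$ the sequence
\begin{equation}\label{fourterm}
0\to\Lie J\to\g\xrightarrow{\ad\gamma}\g\xrightarrow{d\chi}T_\cc\to0
\end{equation}
is exact, where the outer terms are pulled back along $\chi(\gamma)$.
\item The sections of $J$ are the $W$-equivariant maps $t$ from the cameral cover $\tf\to\cc$ to the Cartan torus such that $\alpha(t)=1$ on the hyperplane of every root $\alpha$. For an arbitrary equivariant map one has $\alpha(t)=\pm1$ there. Over a regular semisimple point $a$ the fibre $J_a$ is the torus $T_a$.
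\end{enumerate}

We will also use that torsors under a reductive group extend uniquely from the punctured spectrum of a two-dimensional regular local ring \cite[Th\'eor\`eme 6.13]{CTS}. Together with Lang's theorem and Hensel's lemma, this shows that every $G$-torsor on $U$ is trivial.

\subsection{Torsors on the root stack}

For the rest of this section we work with $\hG$. Everything applies equally to $G$, for which we need only the case $\Sigma=\emptyset$.

\begin{construction}
Choose a generator $\varpi_v$ of each $v\in\Sigma$. Let $R'=R[u_v]_{v\in\Sigma}/(u_v^m-\varpi_v)$, let $U'$ be its punctured spectrum, and let $\Gamma=\mu_m^\Sigma$. Then $U'$ is regular and $\Uc=[U'/\Gamma]$. For a $\hG$-torsor $E$ on $\Uc$ put
\[\Gc_E=(\Res_{U'/U}\underline{\Aut}(E))^\Gamma.\]
This is a smooth affine group scheme over $U$, because $\Gamma$ is linearly reductive. Its Lie algebra $\Vc_E$ is the direct image of $\ad E$. We have $\Gc_E(U)=\Aut(E)$ and $\Gamma(U,\Vc_E)=V_E$.

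Restricting $E$ to $u_v=0$ gives a $\hG$-torsor $E_v$ over $F_v$ together with a homomorphism $\rho_v\colon\mu_m\to\underline{\Aut}(E_v)$. We call this a \emph{marked torsor}. Let $L_v$ be the neutral component of the centraliser of $\rho_v$. It is reductive of maximal rank, its Lie algebra is $\lf_v$, and $\Vc_E\otimes F_v\to\lf_v$ is surjective.
\end{construction}

Let $\wc$ be the finite \'etale cover of the regular semisimple locus of $\cc$ whose fibre at $a$ is $\Hom(\mu_m,\hT_a)$. Let $\cc_L^\circ$ be the preimage of the regular semisimple locus in the Chevalley base of $L=L_v$. The marking defines a map $\cc^\circ_L\to\wc$.

\begin{lemma}\label{marked}
Consider two marked torsors over $F_v$, with groups $L$ and $L'$. Let $S$ be the finite \'etale scheme of connected components of the scheme of isomorphisms between them. Every $s\in S(F_v)$ exhibits $L'$ as an inner form of $L$ and induces an isomorphism $s\colon\cc_L\to\cc_{L'}$. For $a\in\cc_L^\circ(F_v)$, the map $s\mapsto s(a)$ is a bijection from $S(F_v)$ to the set of points of $\cc^\circ_{L'}(F_v)$ with the same image in $\wc$ as $a$.
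\end{lemma}

\begin{proof}
A rational component is an $L$-torsor, which gives the first assertion. The second may be checked over a separable closure. There a marking is conjugate to a homomorphism $\rho$ into the Cartan torus, unique up to $W$. If the two $W$-orbits differ, both sets are empty. Otherwise $S$ is a torsor under $W_\rho/W_L$, where $W_\rho$ is the stabiliser of $\rho$. The map $\cc_L^\circ\to\wc$ is the Galois cover $\tf^{\rm rs}/W_L\to\tf^{\rm rs}/W_\rho$ of a component of $\wc$, and its group is also $W_\rho/W_L$.
\end{proof}

\begin{lemma}\label{onedivisor}
Assume that $\Sigma=\{v\}$, with $v=(x)$ or $v=(\pi)$.
\begin{enumerate}[(a)]
\item The $\hG$-torsors on $\Uc$ are the torsors $E_\rho$ induced by homomorphisms $\rho\colon\mu_m\to\hG$ over $R$. Their isomorphism classes correspond to the conjugacy classes of $\rho$ over $k$.
\item Let $L^+$ be the centraliser of $\rho$ and $L$ its neutral component. Then $\vol\Aut(E_\rho)=|L^+(k)|q^{-\dim L}$, and $V_{E_\rho}\to\lf(R/v)$ is surjective.
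\item For $E_\rho$ and $E_{\rho'}$, every $s\in S(F_v)$ as in Lemma \ref{marked} is induced by an element of $\hG(R/v)$ which conjugates $\rho$ to $\rho'$. In particular, non-isomorphic torsors give disjoint images of $\cc^\circ_L(F_v)$ in $\wc(F_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $R'$ is regular, so a torsor on $\Uc$ extends to an equivariant torsor over $R'$. Its closed fibre is trivial by Lang's theorem and is thus given by a homomorphism $\rho$ over $k$. Since $\mu_m$ is linearly reductive, homomorphisms and equivariant isomorphisms lift from the closed fibre. This gives (a).

The group $\Gc_{E_\rho}$ has the smooth model $(\Res_{R'/R}\hG)^{\mu_m}$. Its special fibre is an extension of $L^+_k$ by a connected unipotent group. This gives the volume in (b), and surjectivity follows from the exactness of $\mu_m$-invariants.

In (c), the scheme $S$ extends to a finite \'etale scheme over the discrete valuation ring $R/v$. So $s$ extends to an $L$-torsor over $R/v$, which is trivial by Lang's theorem.
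\end{proof}

\begin{lemma}\label{finite}
For any $\Sigma$ there are finitely many isomorphism classes of $\hG$-torsors on $\Uc$.
\end{lemma}

\begin{proof}
We first treat vector bundles of rank $N$. The sections of such a bundle over $U'$ form an $R'$-module graded by the characters of $\Gamma$, and each graded piece is free of rank $N$ over $R$. Let $Z$ be the affine $U$-scheme of graded $\Oo_{U'}$-module structures on this graded free module. Since $U'$ is regular of dimension one, every $U$-point of $Z$ lies in the open subscheme where the module is locally free over $U'$. Graded projective modules and their isomorphisms lift along nilpotent thickenings. Hence this open subscheme is smooth, and so are the orbit maps for the group of graded changes of basis. Corollary \ref{orbits} gives finiteness.

Now embed $\hG$ in some $\GL_N$. The quotient $\GL_N/\hG$ is smooth and affine \cite[Theorem 9.4.1]{Al}. The reductions to $\hG$ of a $\GL_N$-torsor $P$ are the $U$-points of the smooth affine $U$-scheme $(\Res_{U'/U}(P/\hG))^\Gamma$. The group $\Gc_P$ acts on it with smooth orbit maps, so Corollary \ref{orbits} applies again.
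\end{proof}

\subsection{The Weyl integration formula}

\begin{lemma}\label{generic}
For almost all $\delta\in V_E$ the point $\chi(\delta)$ is generic. If $b$ is generic, every Higgs bundle above $b$ is regular at every point of $\Uc$. Consequently the groupoid of Higgs bundles above $b$ is equivalent to the groupoid of $\hJ_b$-torsors on $\Uc$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma \ref{sieve} and (R1). At $v\in\Sigma$ the discriminant is non-zero on the fibre of $\Vc_E$ because $L_v$ has maximal rank.

At the points of $\Sigma$ the Higgs field is regular semisimple. Suppose that it is not regular at a closed point $w\notin\Sigma$. The rank of $\ad\delta(w)$ is even, being the rank of an alternating form, so it is at most $|\Phi|-2$. Then all minors of $\ad\delta$ of size $|\Phi|$ vanish to order at least two at $w$. By (R1) this contradicts genericity. The last assertion now follows from (R2).
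\end{proof}

For a Higgs bundle above a generic $b$, the direct image of \eqref{fourterm} is an exact sequence of vector bundles on $U$. Its global sections form a complex of free $R$-modules
\[C=[\,\Lie\hJ_b\to V_E\xrightarrow{\ad\delta}V_E\xrightarrow{d\chi}T_b\cc\,],\]
which we place in homological degrees $3,2,1,0$. The groups $H_0(C)$ and $H_1(C)$ are finite, and the other homology groups vanish.

\begin{lemma}\label{index}
We have $|H_0(C)|/|H_1(C)|=D(\delta)^{-1}$.
\end{lemma}

\begin{proof}
Write $e(C)=\prod_i|H_i(C)|^{(-1)^i}$, and place $C^\vee=\Hom_R(C,R)$ in degrees $3,\dots,0$. For a finite $R$-module $M$, the only non-zero group $\mathrm{Ext}^j_R(M,R)$ is in degree $j=2$, and it has order $|M|$. Hence $|H_{1-i}(C^\vee)|=|H_i(C)|$ and $e(C^\vee)=e(C)^{-1}$.

The invariant form embeds $\Vc_E$ in $\Vc_E^\vee$, and this is an isomorphism away from $\Sigma$. \'Etale-locally at $v\in\Sigma$, let $\hg_i$ be the weight spaces of $\rho_v$. Then
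\[\Vc_E=\hg_0\oplus\bigoplus_{i=1}^{m-1}u_v^i\hg_{-i},\qquad \Vc_E^\vee=\hg_0\oplus\bigoplus_{i=1}^{m-1}u_v^{i-m}\hg_{-i}.\]
So $\Vc_E^\vee/\Vc_E$ is a sum of $F_v$-vector spaces. Filtering by powers of $u_v$ shows that $\ad\delta$ acts invertibly on it, and that the product of the absolute values of its determinants is $D(\delta)^2$.

By the snake lemma, $\ad\delta$ has the same kernel and cokernel sheaves on $\Vc_E$ and on $\Vc_E^\vee$. Up to signs, $C$ is therefore a subcomplex of $C^\vee$, with quotient $[\Lambda\xrightarrow{\ad\delta}\Lambda]$ in degrees $2$ and $1$. Here $\Lambda=V_E^\vee/V_E$ is a compact open subgroup of $\Gamma(U,\Vc_E^\vee/\Vc_E)$. Thus $e(C^\vee)=e(C)D(\delta)^2$, and the lemma follows.
\end{proof}

\begin{proposition}\label{weyl}
Above a generic $b$ there are finitely many $\Aut(E)$-orbits in $V_E$. For every bounded invariant Borel function $f$ on $V_E$,
\[\frac{1}{\vol\Aut(E)}\int_{V_E}D(\delta)f(\delta)\,d\delta=\int_{b\ \mathrm{generic}}\frac{1}{\vol\hJ_b(R)}\sum_{\delta\in\chi^{-1}(b)/\Aut(E)}f(\delta)\,d\mu_\cc(b).\]
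\end{proposition}

\begin{proof}
Let $\delta$ lie above a generic $b$. The direct image of \eqref{fourterm} shows that $\chi\colon\Vc_E\to\cc$ is smooth along $\delta(U)$, and that the orbit map from $\Gc_E$ to $\chi^{-1}(b)$ is smooth. The stabiliser is $\hJ_b$. By Corollary \ref{orbits} there are finitely many orbits, and the orbit of $\delta$ has measure
\[\frac{\vol\Aut(E)}{\vol\hJ_b(R)\cdot|H_1(C)|}\]
in the fibre. In Proposition \ref{fubini} this measure is multiplied by $|H_0(C)|$. We conclude by Lemmas \ref{generic} and \ref{index}.
\end{proof}

For $G$ and $\Sigma=\emptyset$, we see that the $G(R)$-orbits in $\g(R)$ above a generic $b$ form the group $H^1(U,J_b)$, and that this group is finite. The class $\inv\gamma(v)$ is the restriction to $F_v$ of the class of $\gamma$. Likewise $H^1(U,\hJ_b)$ is finite.

\section{Duality for class groups}\label{sec:dual}

In this section we fix a generic $b$ and write $J=J_b$ and $\hJ=\hJ_b$. Cohomology is \'etale cohomology, and $n$ denotes an integer prime to $p$.

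\subsection{Recollection on local duality}

For $\Kc\in D^b_c(U,\Zb/n)$ put $\mathbb{D}\Kc=R\underline{\Hom}(\Kc,\mu_n^{\otimes2})$.

\begin{theorem}[Local duality]\label{localdual}
The groups $H^i(U,\Kc)$ are finite, almost all of them vanish, and the alternating product of their orders is $1$. There is a trace isomorphism $H^4(U,\mu_n^{\otimes 2})\cong\Zb/n$ whose composition with every Gysin map $H^2(F_v,\mu_n)\to H^4(U,\mu_n^{\otimes2})$ is the Hasse invariant. The resulting pairings
\[H^i(U,\Kc)\times H^{4-i}(U,\mathbb{D}\Kc)\to\Zb/n\]
are perfect.
\end{theorem}

Over the strict henselisation of $R$, this is the finiteness theorem and three-dimensional Poincar\'e duality for a punctured spectrum; see \cite[I, 4.7.17]{SGA5} and \cite[XIII and XVII]{ILO}. The form above follows from the Hochschild--Serre spectral sequence for the finite field $k$. It underlies Saito's class field theory of two-dimensional local rings \cite{Sa86,Sa87}.

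\subsection{Duality of regular centralisers}

Let $\Kc_n=R\underline{\Hom}(\Zb/n,J)$. It is represented by the complex $[J\xrightarrow{n}J]$ in degrees $0$ and $1$. Define $\hK_n$ in the same way. Let $j\colon U^\circ\to U$ be the complement of the zeros of $\Delta(b)$. Over $U^\circ$ the groups $J$ and $\hJ$ are dual tori $T$ and $\hT$, so there is a perfect pairing $T[n]\times\hT[n]\to\mu_n^{\otimes2}$. The following is a local counterpart of the duality in \cite{DP,CZ}.

\begin{lemma}\label{dualJ}
This pairing extends uniquely to an isomorphism $\hK_n\cong\mathbb{D}\Kc_n$. The transition maps $\Kc_{nn'}\to\Kc_n$ and $\hK_n\to\hK_{nn'}$ are transposes of each other.
\end{lemma}

\begin{proof}
We first work over the henselisation at a zero $i\colon w\to U$ of $\Delta(b)$. The zero is simple, so inertia acts on the cameral cover through one reflection $s_\alpha$, and the decomposition group preserves $\{\pm\alpha\}$. By (R3), the stalk of $J$ at $w$ is an extension of the group of separable points of $\ker\alpha$ by a uniquely $n$-divisible group. Since $\langle\alpha,\alpha^\vee\rangle=2$, there are three cases.

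\begin{enumerate}[(i)]
\item Both $\alpha$ and $\alpha^\vee$ are primitive. Then $\ker\alpha$ is a torus, and it is the fixed locus of $s_\alpha$. Hence $\Kc_n=j_*T[n]$.
\item We have $\alpha^\vee\in2X_*$. Then $X_*=\Zb\frac{\alpha^\vee}{2}\oplus\alpha^\perp$, so $T=T_1\times T_0$, with $T_1$ ramified of rank one and $T_0=\ker\alpha$ unramified. Hence $\Kc_n=j_!T_1[n]\oplus T_0[n]$.
\item We have $\alpha\in2X^*$. Then $X_*=\Zb\alpha^\vee\oplus\alpha^\perp$, so again $T=T_1\times T_0$. The condition in (R3) is automatic, so $J=j_*T_1\times T_0$. Over the strictly henselian field $K$ at $w$, the torus $T_1$ is the norm one torus of the tame quadratic extension, and $H^1(K,T_1)=0$. Kummer theory gives $\Kc_n=Rj_*T_1[n]\oplus T_0[n]$.
\end{enumerate}

Passing to the dual root datum preserves (i) and exchanges (ii) and (iii), compatibly with the decompositions. On a trait, $\mathbb{D}$ commutes with $j_*$ and exchanges $j_!$ with $Rj_*$ \cite[Dualit\'e, Section 1]{SGA45}. Thus the pairing extends to an isomorphism over each henselisation.

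Now consider the exact sequence
\[\bigoplus_w\Hom(i^*\hK_n,i^!\mathbb{D}\Kc_n)\to\Hom(\hK_n,\mathbb{D}\Kc_n)\to\Hom(j^*\hK_n,j^*\mathbb{D}\Kc_n)\to\bigoplus_w\Hom(i^*\hK_n,i^!\mathbb{D}\Kc_n[1]).\]
The outer terms can be computed on the henselisations. So the last map kills our pairing, and an extension exists. The first term vanishes, because in each of the three cases the stalk lies in strictly lower degrees than the costalk. This gives uniqueness, both locally and globally, so the extension is an isomorphism. The same vanishing holds for two different values of $n$. The assertion about transition maps can therefore be checked on $U^\circ$, where it is clear.
\end{proof}

\subsection{Class numbers and types}

The first proof below follows the pattern of the Cassels--Tate proof that the Birch and Swinnerton-Dyer conjecture is invariant under isogeny \cite[I.7]{Mi}.

\begin{proposition}\label{classnumber}
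We have
\[\frac{|H^1(U,J)|}{\vol J(R)}=\frac{|H^1(U,\hJ)|}{\vol\hJ(R)}.\]
\end{proposition}

\begin{proof}
The groups $J$ and $\hJ$ are smooth over $R$ and have the same dimension. So we may replace the volumes by $|J(k)|$ and $|\hJ(k)|$. By (R3), suitable multiples of our invariant form and of its inverse define homomorphisms $\phi\colon J\to\hJ$ and $\hJ\to J$. Both composites are multiplication by an integer prime to $p$. Hence the $p$-parts of the two sides agree.

Let $\ell\neq p$ be a prime, and let $n$ run through the powers of $\ell$. There are exact sequences
\begin{equation}\label{kummer}
0\to H^{i-1}(U,J)/n\to H^i(U,\Kc_n)\to H^i(U,J)[n]\to0.
\end{equation}
The group $H^0(U,J)=J(R)$ is an extension of $J(k)$ by a pro-$p$ group, and $H^1(U,J)$ is finite. Thus the order of $H^i(U,\Kc_n)$ is bounded in $n$ for $i\leq1$, and the same holds for $\hK_n$. By Theorem \ref{localdual} and Lemma \ref{dualJ} it is then bounded for $i\geq3$. Since the alternating product of the orders is $1$, it is also bounded for $i=2$.

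It follows from \eqref{kummer} that $H^i(U,J)\otimes\Zb_{(\ell)}$ is the direct sum of a $\Qb$-vector space and a finite group. Let $h_i$ be the order of this finite group, and define $\widehat h_i$ similarly. For large $n$ we have $|H^i(U,\Kc_n)|=h_{i-1}h_i$, so duality gives $h_{i-1}h_i=\widehat h_{3-i}\widehat h_{4-i}$. By descending induction,
\begin{equation}\label{orders}
h_i=1\ \text{ for }i\geq4,\qquad h_3=\widehat h_0,\qquad h_2=\widehat h_1.
\end{equation}
The cone of $\phi$ is a constructible complex, so the alternating product of the orders of its cohomology groups is $1$. Moreover $\phi$ is an isomorphism on the $\Qb$-vector spaces above. Therefore $\prod_ih_i^{(-1)^i}=\prod_i\widehat h_i^{(-1)^i}$. By \eqref{orders} this reads
\[\frac{h_0\widehat h_1}{h_1\widehat h_0}=\frac{\widehat h_0h_1}{\widehat h_1h_0}.\]
Hence $h_1/h_0=\widehat h_1/\widehat h_0$, which is the $\ell$-part of the assertion.
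\end{proof}

\begin{proposition}\label{existence}
A $\hJ$-torsor on $\Uc$ of type $\kappa$ exists if and only if the character $\xi\mapsto\prod_{v\in\Sigma}\langle\xi_v,\kappa_v\rangle$ of $H^1(U,J)$ is trivial. In that case there are exactly $|H^1(U,\hJ)|$ isomorphism classes of such torsors.
\end{proposition}

\begin{proof}
Let $r\colon\Uc\to U$ be the projection. Near $\Sigma$ the group $\hJ$ is a torus, and over a strict henselisation the kernel of reduction is uniquely $m$-divisible. Hence $r_*\hJ=\hJ$, and
\[R^1r_*\hJ=R^1r_*\hJ[m]=\bigoplus_{v\in\Sigma}\underline{\Hom}(\mu_m,\hT_{b(v)}).\]
The Leray spectral sequence gives an exact sequence
\[0\to H^1(U,\hJ)\to H^1(\Uc,\hJ)\to\bigoplus_{v\in\Sigma}\Hom_{F_v}(\mu_m,\hT_{b(v)})\xrightarrow{\partial}H^2(U,\hJ),\]
whose middle map sends a torsor to its type. This proves the second assertion, and it remains to determine the kernel of $\partial$. Signs play no role in this. By treating the primary parts of $\kappa$ separately, we may assume that $\kappa$ has $\ell$-power order.

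Restriction identifies $\tau_{\leq1}Rr_*\hJ[m]$ with the derived direct image of $\hJ[m]$ from $U\setminus\Sigma$, because $\mu_m$ is the largest abelian quotient of inertia killed by $m$. So for $n$ a large power of $\ell$, the class $\partial\kappa$ is the image of the Gysin class $g(\kappa)\in H^2(U,\hK_n)$. By \eqref{kummer}, $\partial\kappa$ vanishes if and only if $g(\kappa)$ lies in the subgroup $H^1(U,\hJ)/n$.

We claim that this subgroup is the annihilator of $H^1(U,J)/n\subset H^2(U,\Kc_n)$. An element of $H^1(U,J)/n$ lifts to $H^2(U,\Kc_{nn'})$ for every power $n'$ of $\ell$. An element of $H^1(U,\hJ)/n$ dies in $H^2(U,\hK_{nn'})$ for large $n'$, since the transition map multiplies it by $n'$. By Lemma \ref{dualJ} the two subgroups are orthogonal. Their orders are $h_1$ and $\widehat h_1$, while $|H^2(U,\Kc_n)|=h_1\widehat h_1$ by \eqref{orders}. This proves the claim.

Finally let $\xi\in H^1(U,J)$. By the projection formula and Theorem \ref{localdual}, its pairing with $g(\kappa)$ is the sum of the Hasse invariants of the classes $\beta(\xi_v)\cup\kappa_v$. Here $\beta\colon H^1(F_v,T)\to H^2(F_v,T[n])$ is the Kummer boundary map. These Hasse invariants are the Tate--Nakayama pairings.
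\end{proof}

\section{The main identity and its consequences}\label{sec:proof}

\subsection{The proof of the main identity}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{generic}, the left side of (a) is the sum of a character over the finite group $H^1(U,J_b)$, divided by $\vol J_b(R)$. The right side is the number of $\hJ_b$-torsors on $\Uc$ of type $\kappa$, divided by $\vol\hJ_b(R)$. If the character is non-trivial, both sides vanish by Proposition \ref{existence}. Otherwise they are the two sides of Proposition \ref{classnumber}.

The finiteness assertion in (b) is Lemma \ref{finite}. Apply Proposition \ref{weyl} to $G$ with $\Sigma=\emptyset$, and to each $\hG$-torsor $E$. This turns the two sides of \eqref{mainid} into the two sides of (a), multiplied by $\psi(b,\kappa)$, summed over $\kappa$ and integrated over $b$.
\end{proof}

To descend to $F$ we regard orbital integrals as densities. We give $\cc(\Oo)$ volume $1$ and pull this measure back to $\wc(F)$. We give $\g(\Oo)$ volume $q^{\dim G}/|G(k)|$, and we do the same for all reductive groups over $\Oo$. For $f\in C_c^\infty(\g(F))$, let $I_G(f;y)$ be the locally constant function of $y=(a,\kappa)\in\wc(F)$ defined by
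\[\int_{\g(F)}f(X)\sum_\kappa\langle\inv X,\kappa\rangle\,\psi(\chi(X),\kappa)\,dX=\int_{\wc(F)}I_G(f;y)\psi(y)\,dy.\]
The Jacobian of $\tf\to\cc$ is a unit times $\prod_{\alpha>0}d\alpha$. So the classical Weyl integration formula gives
\[I_G(f;a,\kappa)=|\Delta(a)|^{1/2}\mathbf{O}^\kappa_a(f),\]
where $G(\Oo)$ has volume $1$ and $T_a(F)$ carries the measure defined by a generator of $\bigwedge^{\rm top}X^*$. For trivial $\kappa$ we write $I_G(f;a)$. This is the density of $\chi_*(f\,dX)$, and it makes sense for inner forms of $G$ as well.

\subsection{Finite rings and nodal orders}

Let $\Lambda$ be a finite free $\Oo$-module and $n\geq1$. The map $\lambda\mapsto(\lambda(0),\lambda(\pi^n))$ sends $\Lambda\otimes R$ onto the set of pairs in $\Lambda^2$ which are congruent modulo $\pi^n$. With respect to probability measures, the image of the Haar measure therefore has density
\begin{equation}\label{kernel}
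\sum_if_i\otimes f_i,
\end{equation}
where the $f_i$ are the $L^2$-normalised characteristic functions of the cosets in $\Lambda/\pi^n\Lambda$. We combine this with the following observation.

\begin{lemma}\label{gram}
Let $\varphi_1,\dots,\varphi_s$ be complex functions on a set $Y$. Each $\varphi_i$ is a linear combination of the functions $y\mapsto\sum_j\varphi_j(y)\overline{\varphi_j(y')}$, where $y'\in Y$.
\end{lemma}

\begin{proof}
If $c\in\Cb^s$ is orthogonal to all vectors $(\overline{\varphi_j(y')})_j$, then $\sum_jc_j\varphi_j=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonstd}]
Take $\Sigma=\emptyset$ in \eqref{mainid}. The choice $\psi=1$ gives $\vol G(R)=\vol\hG(R)$. So the Haar probability measures on $\g(R)$ and $\hg(R)$ have the same image in $\cc(R)$. Pushing forward to $\cc(A)$ gives (a).

Pushing forward along $b\mapsto(b(0),b(\pi^n))$ and using \eqref{kernel}, we find
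\[\sum_iI_G(f_i;a)I_G(f_i;a')=\sum_iI_{\hG}(\widehat f_i;a)I_{\hG}(\widehat f_i;a').\]
Let $e_a$ be the function on $\g(\Oo/\pi^n)$ which represents the linear form $I_G(-;a)$, and define $\widehat e_a$ similarly. The identity says that the families $(e_a)$ and $(\widehat e_a)$ have the same Gram matrix. Hence $e_a\mapsto\widehat e_a$ extends to an isometry between their spans. To obtain $\widehat f$, project $f$ orthogonally to the first span and apply this isometry.
\end{proof}

Pushing forward along $b\mapsto b(0)$ gives in the same way
\begin{equation}\label{nsfl}
I_G(1_{\g(\Oo)};a)=I_{\hG}(1_{\hg(\Oo)};a).
\end{equation}

\subsection{The Fundamental Lemma}

An unramified endoscopic group $H$ is given by an element $\kappa\in X^*\otimes\Cb^\times$ and an element $\sigma\in W\theta$ fixing $\kappa$. The coroots of $H$ are those on which $\kappa$ is trivial, and Frobenius acts on its based root datum through $\sigma$. In particular $H$ satisfies Situation \ref{sit}(b).

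We may assume that $\kappa$ has finite order $m$ prime to $p$. Indeed, the transfer factor depends only on the component of $\kappa$ in the diagonalisable group with character group $(X_*/\Zb\Phi_H^\vee)_\sigma$. This character group has no $p$-torsion, since $p\nmid|W\rtimes\langle\theta\rangle|$. So the points of finite order prime to $p$ are Zariski dense in each component. We choose one on which no further coroot is trivial.

By Lang's theorem, $\hG$ has a maximal torus over $\Oo$ on whose cocharacters Frobenius acts through $\sigma$. The element $\kappa$ defines a homomorphism $\rho_H$ from $\mu_m$ to this torus. The neutral component of its centraliser is $\hH$. We obtain a map $y\colon\cc_H^\circ=\cc^\circ_{\hH}\to\wc$, whose Jacobian has absolute value $D$. The identity in Theorem \ref{classical} now reads
\[I_G(f;y(a_H))=I_H(f^H;a_H).\]

Consider any marked torsor over $F$, with group $L$, and let $f_L\in C_c^\infty(\lf(F))$. By Lemma \ref{marked}, the image in $\wc(F)$ of the measure $D(Y)f_L(Y)\,dY$ has density
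\begin{equation}\label{density}
\sum_{s\in S(F)}I_L(f_L;s(a_H))
\end{equation}
at $y(a_H)$. Here $S$ compares $\rho_H$ with the given marked torsor, and each $s$ exhibits $L$ as an inner form of $\hH$.

\begin{proof}[Proof of Theorem \ref{classical} for $f=1_{\g(\Oo)}$]
Take $\Sigma=\{(x)\}$, and let $\psi$ depend only on $(b(0),\kappa)$. Then \eqref{mainid} is an equality of measures on $\wc(F)$ with locally constant densities. We compare these densities at $y(a_H)$.

On the left we find $I_G(1_{\g(\Oo)};y(a_H))$. On the right, \eqref{density} and Lemma \ref{onedivisor}(c) show that only $E_{\rho_H}$ contributes. For this torsor the sum \eqref{density} has $|L^+(k)/L(k)|$ equal terms. By Lemma \ref{onedivisor}(b) this factor cancels against $\vol\Aut(E_{\rho_H})$. We obtain
\[I_G(1_{\g(\Oo)};y(a_H))=I_{\hH}(1_{\widehat\h(\Oo)};a_H).\]
By \eqref{nsfl} for $H$, the right side equals $I_H(1_{\h(\Oo)};a_H)$.
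\end{proof}

\subsection{Transfer}

For general test functions, inner forms of $\hH$ appear on the dual side. We remove them by using the main identity along the divisor $\pi=0$.

\begin{proposition}\label{inner}
Let $L$ be an inner form of $\hG$ over $F$. For every $f_L\in C_c^\infty(\lf(F))$ there is an $f\in C_c^\infty(\g(F))$ with $I_L(f_L;a)=I_G(f;a)$ for all regular semisimple $a$.
\end{proposition}

\begin{proof}
The assertion involves only the Lie algebras and their maps to $\cc$. These do not change under isogenies of degree prime to $p$, and a central torus splits off. So we may assume that $\hG$ is adjoint. Then $L$ is given by a class in $H^1(F,\hG)$.

We first extend this class to a root stack over $\Oo$. Let $A\subset\hG$ be a maximal torus over $\Oo$ which is anisotropic, for instance a twisted Coxeter torus. Let $Z$ be the centre of the simply connected cover of $\hG$. The map $H^1(F,\hG)\to H^2(F,Z)$ is injective, by the theorem of Kneser and Bruhat--Tits \cite{BT}. The map $H^1(F,A)\to H^2(F,Z)$ is surjective, because $H^2$ of an anisotropic torus vanishes. So our class comes from $H^1(F,A)=H^1(k,X_*(A))$. This group is killed by an integer $m$ prime to $p$. Hence the class is induced from the $\mu_m$-torsor $F(\pi^{1/m})$ by a homomorphism $\rho\colon\mu_m\to A$ over $\Oo$.

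Take $\Sigma=\{v\}$ with $v=(\pi)$, and let $E=E_\rho$. Then $V_E=\Lambda\otimes_\Oo R$ for a lattice $\Lambda\subset\lf(F)$. Let $Y\subset\wc(F_v)$ be the image of $\cc^\circ_{L_v}(F_v)$. For $N\geq1$ and locally constant functions $\psi_0$ on $\cc(\Oo)^2$, apply \eqref{mainid} to
\[\psi(b,\kappa)=1_Y(b(v),\kappa)\cdot\min(D^{-1},N)\cdot\psi_0(b(0),b(\pi^n)).\]
We regard both sides as measures on $\cc(\Oo)^2$. By Lemma \ref{onedivisor}(c), only $E$ contributes to the right side. By \eqref{kernel} and dominated convergence, this side tends as $N\to\infty$ to the measure whose density is a positive multiple of
\[K(a,a')=\sum_iI_L(f_i;a)I_L(f_i;a').\]

On the left side, $\psi_0$ is multiplied by a bounded function of $\gamma\bmod\pi$. Put $\Oo_n=R/(x(x-\pi^n))$. After integration along the fibres of $\g(R)\to\g(\Oo_n)$, this function becomes a function $\varphi_N$ on the finite set $\g(\Oo_n/\pi)$. So the left side has density $I_{G\times G}(\varphi_N;-)$, up to a constant. These measures lie in a finite-dimensional space which does not depend on $N$. Their limit lies in the same space. Hence $K=I_{G\times G}(\varphi;-)$ for some $\varphi\in C_c^\infty(\g(F)^2)$.

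It follows that each $K(-,a')$ has the form $I_G(f;-)$. By Lemma \ref{gram} so has each $I_L(f_i;-)$. This proves the proposition for functions on $\Lambda/\pi^n\Lambda$, for every $n$. The general case follows by scaling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{classical} for general $f$]
Multiplying $X$ by a square in $F^\times$ does not change $\inv X$, by the homogeneity of the Kostant section. So after scaling we may assume that $f$ is one of the functions $f_i$ of \eqref{kernel}, for $\Lambda=\g(\Oo)$ and some $n\geq1$.

Take $\Sigma=\{v,v'\}$ with $v=(x)$ and $v'=(x-\pi^n)$. Let $\psi$ depend only on the image of $(b,\kappa)$ in $\wc(F)^2$. By \eqref{kernel}, the density of the left side of \eqref{mainid} is a positive multiple of
\[K(y,y')=\sum_iI_G(f_i;y)I_G(f_i;y').\]
The right side is a finite sum over torsors $E$. For each $E$, the image of $V_E$ in $\lf_v(F)\oplus\lf_{v'}(F)$ is an $\Oo$-lattice. Its characteristic function is a finite sum of products of test functions. So \eqref{density} shows that for fixed $y'$ the function $a_H\mapsto K(y(a_H),y')$ is a finite sum of functions $I_L(f_L;a_H)$, where each $L$ is an inner form of $\hH$. By Proposition \ref{inner}, applied to $H$, it has the form $I_H(f^H;a_H)$.

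Complex conjugation of $I_G(f_i;a,\kappa)$ amounts to inverting $\kappa$. Lemma \ref{gram} therefore shows that each $I_G(f_i;-)$ is a linear combination of the functions $K(-,y')$. This completes the proof.
\end{proof}

\end{document}
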